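\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\tot}{_{\mathrm{tot}}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
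\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Maxwell--Pauli below the critical charge]{The many-body Maxwell--Pauli system below the critical charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global wellposedness in $H^2\times H^2\times H^1$ for $N$ electrons with spin, coupled to fixed point nuclei and to their own classical Maxwell field, in the whole interior of the parameter range where the energy is bounded below. For a one-electron atom this is the range below the critical charge of Fr\"ohlich, Lieb and Loss. For arbitrary charges the system is locally wellposed, and a solution can break down only by concentrating a zero mode of the Pauli operator at a nucleus. The spin interacts with the magnetic field as in the Zakharov system. As Guo and Nakanishi do for that system, we prove a Strichartz estimate for the linear equation with a potential solving a wave equation, whose constant is fixed by the energy of the wave.
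\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The Maxwell--Pauli system}
Consider $N\ge1$ nonrelativistic electrons moving among $K\ge0$ nuclei, of charges $Z_l>0$ and fixed positions $X_l\in\R^3$, together with the classical electromagnetic field that the electrons generate. In the Coulomb gauge they obey the Maxwell--Pauli system
\EQ{\label{MP}
 \begin{cases} i\dot\psi=H(A)\psi, & \psi(t):\R^{3N}\to(\C^2)^{\otimes N},\\
 \Box A=4\pi\al^2\,\PP J[\psi,A], & A(t):\R^3\to\R^3,\quad \operatorname{div}A=0.\end{cases}}
Here $\al>0$ is the fine structure constant, $\Box:=\al^2\p_t^2-\Delta$, and $\PP$ projects onto divergence-free fields. With $B:=\curl A$, $p_j:=-i\na_{x_j}$, and the Pauli matrices $\si_j$ acting on the $j$-th spin, the Hamiltonian is
\EQ{\label{def H}
 H(A)&:=\sum_{j=1}^N\big[(p_j+A(x_j))^2+\ga\,\si_j\cdot B(x_j)\big]+V,\\
 V&:=\sum_{j<k}\frac1{|x_j-x_k|}-\sum_{j,l}\frac{Z_l}{|x_j-X_l|}.}
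The physical value is $\ga=1$, for which the bracket is the Pauli operator $[\si_j\cdot(p_j+A(x_j))]^2$. We also allow $\ga=0$, which gives the many-body Maxwell--Schr\"odinger system.

All wave functions are antisymmetric. We regard them as functions of $x=x_1\in\R^3$ with values in $\h:=L^2(\R^{3N-3};(\C^2)^{\otimes N})$, and put
\EQ{\label{def norm}
 \|\psi\|_q:=\|\psi\|_{L^q(\R^3;\h)}.}
The symbols $\na$, $p$, $\si$ without an index refer to the first particle, while $H^s$ is the Sobolev space in all the variables. In this notation the current is
\EQ{\label{def J}
 J[\psi,A]:=-N\big\{2\re\LR{\psi,(p+A)\psi}_\h+\ga\curl\LR{\psi,\si\psi}_\h\big\}.}

The flow conserves $\|\psi\|_2$, which we normalize to $1$, and the energy
\EQ{\label{def E}
 \cE:=\LR{\psi,H(A)\psi}+\frac{\|\p A\|_2^2}{8\pi\al^2},\qquad \p A:=(\al\dot A,\na A).}
We write $U=(\psi,A,\dot A)$, and denote by $\X^s$ the space of such triples in $H^s\times H^s\times H^{s-1}$ whose last two components are divergence-free. The energy is finite on $\X^1$, and $H^2$ is the operator domain of $H(A)$.

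For $\ga=1$ the energy need not be bounded below. The reason is the existence of \emph{zero modes}, that is, of solutions $0\ne\phi\in H^1(\R^3;\C^2)$ to
\EQ{\label{zero}
 \si\cdot(p+A)\phi=0,}
discovered by Loss and Yau \cite{LY}. When a zero mode is shrunk towards a nucleus, its kinetic energy stays zero, while the Coulomb energy and the field energy scale at the same rate. We say that the parameters are \emph{strictly stable} if
\EQ{\label{S}
 \inf_{\|\psi\|_2=1,\ A}\big\{\LR{\psi,H(A)\psi}+\beta\|B\|_2^2\big\}>-\I\quad\text{for some }\beta<\frac1{8\pi\al^2}.}
In other words, the energy remains bounded below after a small increase of $\al$. Three static results will be quoted, all for $\ga=1$.
\begin{itemize}
\item For $N=K=1$ there is a critical charge $Z_c$, a finite multiple of $\al^{-2}$, such that the energy is bounded below for $Z_1<Z_c$ and unbounded below for $Z_1>Z_c$ (Fr\"ohlich, Lieb and Loss \cite{FLL}, with \cite{LY}).
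\item For all $N$ and $K$, the energy is bounded below if $\al\le0.06$ and $\al^2\max Z_l\le0.041$ (Lieb, Loss and Solovej \cite{LLS}, after Fefferman \cite{F}).
\item If $A\in L^3(\R^3)$ has a zero mode, then
\EQ{\label{FL}
 \|A\|_3\ge3(\pi/2)^{2/3},}
and the constant is attained (Frank and Loss \cite{FL}).
\end{itemize}

It is natural to ask whether stability of the energy leads to a wellposed global dynamics. For one particle without spin or nuclei the answer is known. Weak solutions were constructed by Guo, Nakamitsu and Strauss \cite{GNS}, global wellposedness above the energy space was proved by Nakamura and Wada \cite{NW}, and the energy space was reached by Bejenaru and Tataru \cite{BT}. For several particles without spin, Petersen \cite{P} obtained unique local solutions. For $\ga=1$, Kieffer \cite{Ki} constructed global weak solutions of finite energy under a stability assumption, by a method that gives neither uniqueness nor persistence of regularity. To our knowledge, global wellposedness has remained open for $N\ge2$, and for $\ga=1$ even with one electron and no nucleus.

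The obstacle created by the spin appears if we keep only the spin terms of \eqref{MP} for $N=1$:
\EQ{
 i\dot\psi+\Delta\psi=(\si\cdot B)\psi,\qquad \Box B=4\pi\al^2\Delta\PP\LR{\psi,\si\psi}.}
This is a matrix version of the Zakharov system, and the energy controls the wave $B$ only in $L^2$. For $\ga=0$, the projection $\PP$ allows one to move the derivative in $J$ to the factor of lower frequency. The spin current is already divergence-free, so there is no such gain for it. The first order term $A\cdot p$ and the Coulomb singularities must be handled at the same time.

Our main result answers the question for data in the operator domain.

\begin{thm}\label{main}
Let $\ga\in\{0,1\}$, with arbitrary $N,K,Z_l,X_l,\al$. For every $U_0\in\X^2$ with normalized wave function, \eqref{MP} has a unique maximal solution $U\in C((T_-,T_+);\X^2)$ with $U(0)=U_0$. It conserves $\|\psi\|_2$ and $\cE$, and it depends continuously on $U_0$ in $C(I;\X^2)$ for each compact $I\subset(T_-,T_+)$. Exactly one of the following holds for $t\ge0$, and likewise for $t\le0$.
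\begin{enumerate}
\item $\|B(t)\|_2$ is bounded. In this case $T_+=\I$, $(\psi,\p A)$ is bounded in $H^1\times L^2$, and $\|U(t)\|_{\X^2}\le\exp(Ce^{Ct})$ for some $C$.
\item $\la_n:=\|B(t_n)\|_2^2\to\I$ for some $t_n\to T_+$. In this case $\ga=1$ and \eqref{S} fails. Moreover, for some nucleus $X_l$ and along a subsequence, $\la_n^{-1}A(t_n,X_l+x/\la_n)$ converges weakly in $\dot H^1$ to a potential that has a zero mode, and
\EQ{\label{conc}
 \liminf_{n\to\I}\|A(t_n)\|_{L^3(|x-X_l|<r)}\ge3(\pi/2)^{2/3}\quad\text{for all }r>0.}
\end{enumerate}
In particular, \eqref{S} implies global wellposedness in $\X^2$.
\end{thm}

\begin{cor}\label{cor}
The system \eqref{MP} is globally wellposed in $\X^2$ in each of the following cases:
\begin{itemize}
\item[(a)] $\ga=1$, $N=K=1$ and $Z_1<Z_c$;
\item[(b)] $\ga=1$, $\al<0.06$ and $\al^2\max Z_l<0.041$, with any $N$ and $K$;
\item[(c)] $\ga=0$ or $K=0$, with no other restriction.
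\end{itemize}
\end{cor}

\begin{rem}
For $\al=1/137$, case (b) covers all atoms and molecules whose nuclear charges are at most $760$. By \eqref{conc}, a solution is global for any charges if $\|A(t)\|_3$ stays below a number smaller than the constant in \eqref{FL}.
\end{rem}
\begin{rem}
We do not prove that case (2) actually occurs for $Z_1>Z_c$. We also do not prove uniqueness in the energy space $\X^1$.
\end{rem}

\subsection{Strichartz estimate with a wave potential}
Our approach has parallels with the work of Guo and Nakanishi \cite{GN} on the Zakharov system in four dimensions. They keep the large wave inside the linear Schr\"odinger equation, and prove a Strichartz estimate that depends on the wave only through its $L^2$ norm. They identify the admissible size of the wave by taking rescaled weak limits of the potential, which reduces the matter to a static operator. We prove an estimate of a similar form, and adapt the second step to describe breakdown. In three dimensions the Strichartz estimate can be proved directly, at the price of a logarithm. The compactness step needs only one profile, and the static obstruction that it detects is \eqref{zero}.

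First we recall the estimates for the free equations on $\R^3$, due to Keel and Tao \cite{KT} and to Strichartz \cite{St}.
\begin{lem}\label{lem:free}
We have $\|e^{it\Delta}f\|_{L^2_tL^6_x}\lec\|f\|_2$ and $\|e^{\pm it\sqrt{-\Delta}}f\|_{L^4_tL^4_x}\lec\|f\|_{\dot H^{1/2}}$.
\end{lem}
A wave of finite energy need not belong to $L^2_tL^\I_x$. The following substitute is due to Joly, M\'etivier and Rauch \cite{JMR}. We include its short proof, since the exact power of the logarithm matters below.
\begin{lem}\label{lem:wave}
Let $|I|\le1$, $\La\ge e$ and $A\in C(I;H^2)\cap C^1(I;H^1)$. Then on $I$,
\EQ{
 \|A\|_{L^2L^\I}\lec\sqrt{\log\La}\,\big(\|\p A\|_{L^\I L^2}+\|\Box A\|_{L^1L^2}\big)+\La^{-1/2}\|\na^2A\|_{L^\I L^2}.}
\end{lem}
The main linear estimate of this paper is the following. The norm on the left is that of \eqref{def norm}, with $q=\I$.
\begin{thm}\label{thm:Stz}
For every $M\ge1$ there are $\eta_*\in(0,1)$ and $C_*<\I$ with the following property. Let $I$ be a compact interval, let $\La\ge e$, and let $A\in C(I;H^2)\cap C^1(I;H^1)$ be divergence-free, with $\Box A\in L^1L^2$ and
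\EQ{\label{cond A}
 \|\p A\|_{L^\I L^2}\le M,\qquad \|\na^2A\|_{L^\I L^2}^2\le\La,\qquad |I|\log\La\le\eta_*.}
Then every $\psi\in C(I;H^2)\cap C^1(I;L^2)$, with $g:=i\dot\psi-H(A)\psi$, satisfies
\EQ{\label{Stz}
 \|\psi\|_{L^2L^\I}\le{}&C_*\sqrt{\log\La}\,\big[(1+\|\Box A\|_{L^1L^2})\|\psi\|_{L^\I H^1}+\|g\|_{L^2L^2}\big]\\
 &+C_*\La^{-1/2}\|\psi\|_{L^\I H^2}.}
\end{thm}
Thus, above the energy level, the wave affects the estimate only through $\log\La$. Each of $A$ and $\psi$ costs a factor $\sqrt{\log\La}$, and each feeds into the equation of the other. On intervals of length $\sim1/\log\La$ the losses are exactly absorbed. No shorter length would serve, because global existence will come from the divergence of the harmonic series.

Several other devices are borrowed. Strichartz estimates on intervals whose length depends on the frequency go back to \cite{BGT,KTz}, and were applied to the Maxwell--Schr\"odinger system in \cite{NW}. Trading two space derivatives for one time derivative is the device of Ozawa and Tsutsumi \cite{OT} for the Zakharov system. The logarithmic arguments for global existence and for uniqueness are in the tradition of \cite{BG,Y,JMR}. The rescaling in Section \ref{sect:var} is close to the variational argument of \cite{FLL}.

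\subsection{Outline of paper}
Section \ref{sect:pre} contains product estimates, the linear propagator and a truncated system. Theorem \ref{thm:Stz} is proved in Section \ref{sect:Stz}. Section \ref{sect:var} concerns the energy and the formation of zero modes. We use Theorem \ref{thm:Stz} to bound the $\X^2$ norm in Section \ref{sect:apriori}, and to bound differences in $\X^1$ in Section \ref{sect:diff}. The proof of Theorem \ref{main} is completed in Section \ref{sect:GWP}.

\section{Preliminaries}\label{sect:pre}
Implicit constants may depend on $N,K,Z_l,\al$. Any further dependence is shown by a subscript or announced in the text.

\subsection{Product estimates}
Let $\Delta\tot$ and $\na\tot$ act on all the particles. Then $H(A)=-\Delta\tot+V+Q(A)$, where
\EQ{\label{def Q}
 Q(A):=\sum_j\big[2A(x_j)\cdot p_j+|A(x_j)|^2+\ga\,\si_j\cdot B(x_j)\big].}
By antisymmetry, it always suffices to estimate the term $j=1$. The inequalities
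\EQ{\label{GN}
 &\|\psi\|_6\lec\|\na\psi\|_2,\qquad \|\psi\|_\I+\|\na\psi\|_3\lec\|\psi\|_{H^1}^{1/2}\|\psi\|_{H^2}^{1/2},\\
 &\|\na\psi\|_4^2\lec\|\psi\|_\I\|\psi\|_{H^2}}
hold for $\h$-valued functions with the usual proofs. The last one is an integration by parts in $\int|\p_k\psi|_\h^4\,dx$. Hardy's inequality gives $\|V\psi\|_2\lec\|\psi\|_{H^1}$.

Put $b:=\|B\|_2=\|\na A\|_2$, so that $\|A\|_6\lec b$. H\"older's inequality in $x$ and \eqref{GN} yield
\begin{align}
 \|Q(A)\psi\|_2&\lec(\|A\|_\I+b^2)\|\psi\|_{H^1}+b\|\psi\|_\I,\label{Q1}\\
 \|Q(A)\psi\|_2&\lec(b+b^2)\|\psi\|_{H^1}^{1/2}\|\psi\|_{H^2}^{1/2},\label{Q2}\\
 |\LR{\psi,Q(A)\psi}|&\le\tfrac14\|\na\tot\psi\|_2^2+Cb^4\|\psi\|_2^2.\label{Q3}
\end{align}
For \eqref{Q3}, the three terms of $Q$ are bounded by $\|A\|_6\|\psi\|_3\|\na\psi\|_2$, $\|A\|_6^2\|\psi\|_3^2$ and $b\|\psi\|_4^2$. Consequently $H(A)$ is self-adjoint on $H^2$, and for $b\le M$,
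\EQ{\label{ell}
 \|\psi\|_{H^2}&\sim_M\|H(A)\psi\|_2+\|\psi\|_2,\\
 \LR{\psi,H(A)\psi}&\ge\tfrac12\|\na\tot\psi\|_2^2-C_M\|\psi\|_2^2.}
As in \eqref{Q2}, the map $A\mapsto Q(A)$ is a continuous quadratic polynomial from $H^1$ to the bounded operators $H^2\to L^2$.

Schematically $J=\psi\na\psi+A\psi\psi$. For time-dependent $A$ we write $\dot Q:=\p_tQ(A)$, which is $\dot A\na+\dot AA+\na\dot A$ schematically. Hence, if $\|\psi\|_{H^1}+b\le M$, then \eqref{GN} gives
\begin{align}
 \|J\|_2&\lec_M1+\|\psi\|_\I,\label{J0}\\
 \|\na J\|_2&\lec_M(1+\|\psi\|_\I)\|\psi\|_{H^2}+\|\na^2A\|_2,\label{J1}\\
 \|\dot Q\psi\|_2&\lec_M\|\dot A\|_4\|\psi\|_\I^{1/2}\|\psi\|_{H^2}^{1/2}+(1+\|\psi\|_\I)\|\na\dot A\|_2.\label{dotQ}
\end{align}
Similarly, $J$ is a continuous polynomial map $H^2\times H^2\to H^1$. On a ball of radius $R$ in $H^2\times H^2$ it satisfies
\EQ{\label{Jdiff}
 \|J[\psi_1,A_1]-J[\psi_2,A_2]\|_2\lec_R\|\psi_1-\psi_2\|_{H^1}+\|A_1-A_2\|_{H^1},}
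because $\psi_k$ and $A_k$ are bounded in $L^\I$ and $\na\psi_k$ is bounded in $L^3$.

\subsection{The linear propagator}
Let $\phi,\psi\in C(I;H^2)\cap C^1(I;L^2)$, and let $G(t):H^2\to L^2$ be symmetric and $C^1$ in norm. Taking difference quotients, and moving $G$ onto $\phi$ in the term that contains the increment of $\psi$, we obtain
\EQ{\label{Leib}
 \p_t\LR{\phi,G\psi}=\LR{\dot\phi,G\psi}+\LR{G\phi,\dot\psi}+\LR{\phi,\dot G\psi}.}

Now let $A\in C^1(I;H^1)$. The operators $H(A(t))$ are self-adjoint on the common domain $H^2$, and they are $C^1$ in $t$. By Kato's theorem \cite{Ka}, they generate a unitary propagator $\cU(t,s)$ such that for $\psi(s)\in H^2$, the function $\psi(t)=\cU(t,s)\psi(s)$ belongs to $C(I;H^2)\cap C^1(I;L^2)$ and solves $i\dot\psi=H(A)\psi$. Apply \eqref{Leib} with $G=H(A)$ and with $\phi$ another such solution. The first two terms on the right cancel, and therefore
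\EQ{\label{dotpsi}
 \dot\psi(t)=\cU(t,s)\dot\psi(s)-i\int_s^t\cU(t,\tau)\dot Q\psi(\tau)\,d\tau.}
With \eqref{ell} and Gronwall's inequality, this bounds $\cU(t,s)$ on $H^2$ in terms of $|I|$ and $\|A\|_{C^1H^1}$. If $\cU'$ is the propagator for another potential $A'$ in a fixed bounded set of $C^1H^1$, then Duhamel's formula gives
\EQ{\label{Udiff}
 \|(\cU-\cU')(t,s)\phi\|_2\lec|t-s|\,\|A-A'\|_{L^\I H^1}\|\phi\|_{H^2}.}

\subsection{The truncated system}
For $1\le n\le\I$, let $\Pi_n$ be the Fourier restriction to $|\xi|\le n$. Consider
\EQ{\label{MPn}
 i\dot\psi=H(A)\psi,\qquad \Box A=4\pi\al^2\Pi_n\PP J[\psi,A],\qquad A=\Pi_n\PP A.}
The case $n=\I$ is \eqref{MP}. By a \emph{solution} we mean one in $C(I;\X^2)$ with $\|\psi\|_2=1$. Then $\psi\in C^1L^2$ and $A\in C^2L^2$. By \eqref{Leib},
\[
 \p_t\LR{\psi,H(A)\psi}=\LR{\psi,\dot Q\psi}=-\int J\cdot\dot A\,dx,
\]
so $\cE$ is conserved for every $n$.

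\begin{lem}\label{lem:trunc}
For $n<\I$, the Cauchy problem for \eqref{MPn} has a local solution, whose time of existence is bounded below in terms of $n$ and $\|U(0)\|_{\X^2}$.
\end{lem}
\begin{proof}
For $A$ in a ball of $C^1([-T,T];\Pi_n\PP L^2)$, put $\psi_A:=\cU(t,0)\psi(0)$. Let $\tilde A$ solve the wave equation in \eqref{MPn} with the given data and the current $J[\psi_A,A]$. The functions $\psi_A$ are bounded in $H^2$. After the derivative is moved off $\psi_A-\psi_{A'}$ by the product rule, the difference of two currents is a sum of $L^1$ functions and their first derivatives, with norms $\lec_n\|\psi_A-\psi_{A'}\|_2+\|A-A'\|_2$. Both $\Pi_n$ and $\Pi_n\na$ map $L^1$ to $L^2$. By \eqref{Udiff}, $A\mapsto\tilde A$ is therefore a contraction for small $T$.
\end{proof}

\section{Strichartz with a wave potential}\label{sect:Stz}
Let $P_{\le\La}$ be the multiplier in $x\in\R^3$ with symbol $\chi(|\xi|/\La)$, where $\chi\in C_c^\I(\R)$ is even and equals $1$ near $0$. Put $P_1:=P_{\le1}$, and $P_\la:=P_{\le\la}-P_{\le\la/2}$ for $\la=2,4,8,\dots$.

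\subsection{Wave part}
\begin{proof}[Proof of Lemma \ref{lem:wave}]
Bernstein's inequality gives $\|(1-P_{\le\La})A\|_\I\lec\La^{-1/2}\|\na^2A\|_2$. For the low frequencies, Duhamel's formula and a rescaling of time reduce the claim to free waves of unit speed on a bounded interval. With $D:=\sqrt{-\Delta}$, we need to bound
\[
 \mathcal T(f_0,f_1):=D^{-1}P_{\le\La}\big(\cos(tD)f_0+\sin(tD)f_1\big)
\]
from $L^2\times L^2$ to $L^2_tL^\I_x$. The operator $\mathcal T\mathcal T^*$ is the space-time convolution with the kernel $k(t,x)$ of $D^{-2}P_{\le\La}^2\cos(tD)$. In polar coordinates,
\EQ{
 k(t,x)=c\int_{-1}^1\La\,m\big(\La(t+\theta|x|)\big)\,d\theta,}
where $m\in\mathcal S(\R)$ is the Fourier transform of $\chi^2$. Hence $|k|\lec\La$ everywhere. If $|x|\le|t|/2$, then $|k|\lec1/|t|$ by the decay of $m$. If $|x|>|t|/2$, then $|k|\lec\|m\|_1/|x|\lec1/|t|$. Thus $\sup_x|k|\lec\min(\La,1/|t|)$, whose integral over a bounded interval is $O(\log\La)$. Young's inequality in $t$ gives $\|\mathcal T\mathcal T^*\|\lec\log\La$.
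\end{proof}

\subsection{Schr\"odinger part}
\begin{lem}\label{lem:short}
Let $T:=|I|\le1$, $\La\ge e$, $\psi\in C(I;H^2)\cap C^1(I;L^2)$ and $f:=(i\p_t+\Delta\tot)\psi$. Then on $I$,
\EQ{\label{short}
 \|\psi\|_{L^2L^\I}\lec\sqrt{\log\La}\,\big(\|\psi\|_{L^\I H^1}+T^{1/2}\|f\|_{L^2L^2}\big)+\La^{-1/2}\|\psi\|_{L^\I H^2}.}
\end{lem}
\begin{proof}
The first estimate of Lemma \ref{lem:free} extends to $\h$-valued functions, by expansion in an orthonormal basis and Minkowski's inequality. The free evolution of the other particles is unitary on $\h$. So the same estimate holds for $e^{it\Delta\tot}$ in $L^2_tL^6(\R^3;\h)$.

For each dyadic $\la$, cut $I$ into $\la$ intervals $I_k$ of length $T/\la$. On $I_k$, start Duhamel's formula at a time where $\|P_\la\psi\|_2$ is smallest. This gives
\EQ{
 \|P_\la\psi\|_{L^2(I_k;L^6)}^2&\lec\min_{I_k}\|P_\la\psi\|_2^2+\|P_\la f\|_{L^1(I_k;L^2)}^2\\
 &\le\frac\la T\|P_\la\psi\|_{L^2(I_k;L^2)}^2+\frac T\la\|P_\la f\|_{L^2(I_k;L^2)}^2.}
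Sum over $k$, apply $\|P_\la\psi\|_\I^2\lec\la\|P_\la\psi\|_6^2$, and sum over $\la$. The result is
\EQ{
 \sum_\la\|P_\la\psi\|_{L^2L^\I}^2\lec T^{-1}\|\psi\|_{L^2H^1}^2+T\|f\|_{L^2L^2}^2.}
Now \eqref{short} follows by the Cauchy--Schwarz inequality over $\la\le\La$, and by $\|P_\la\psi\|_\I\lec\la^{-1/2}\|\psi\|_{H^2}$ for $\la>\La$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Stz}}
Put $T:=|I|$, $L:=\log\La\ge1$ and $S:=\|\psi\|_{L^2L^\I}$, which is finite. By Lemma \ref{lem:wave} and \eqref{cond A},
\[
 \|A\|_{L^2L^\I}\lec_ML^{1/2}(1+\|\Box A\|_{L^1L^2}).
\]
We apply Lemma \ref{lem:short} with $f=g+V\psi+Q(A)\psi$. By \eqref{Q1},
\EQ{
 \|f\|_{L^2L^2}\lec_M\|g\|_{L^2L^2}+L^{1/2}(1+\|\Box A\|_{L^1L^2})\|\psi\|_{L^\I H^1}+S.}
In \eqref{short} this is multiplied by $(TL)^{1/2}\le\eta_*^{1/2}$. The first two terms then fit into the right side of \eqref{Stz}. The last one contributes $C_M\eta_*^{1/2}S$, which is absorbed if $\eta_*$ is small. \qed

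\section{Stability constraint}\label{sect:var}
The results of this section concern a fixed time.

\begin{lem}\label{lem:energy}
Let $U\in\X^1$, with $\|\psi\|_2=1$ and $\cE\le E$.
\begin{enumerate}
\item If $\|B\|_2\le M$, then $\|\psi\|_{H^1}+\|\p A\|_2\lec_{E,M}1$.
\item If \eqref{S} holds, then $\|B\|_2$ is bounded in terms of $E$ and the parameters.
\item Condition \eqref{S} holds if $\ga=0$ or $K=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Claim (1) follows from \eqref{ell}. Under \eqref{S} we have $((8\pi\al^2)^{-1}-\beta)\|B\|_2^2\le E+C$, which is (2). For (3), take $\beta=0$. If $K=0$, then $H(A)\ge0$. If $\ga=0$, the diamagnetic and Hardy inequalities give $\LR{\psi,H(A)\psi}\ge y^2-Cy$, where $y:=\|\na\tot|\psi|\|_2$.
\end{proof}

When \eqref{S} fails, a large field at bounded energy must have a profile of a special kind.

\begin{prop}\label{prop:zero}
Let $\ga=1$. Let $U_n\in\X^1$ satisfy $\|\psi_n\|_2=1$, $\cE(U_n)\le E$ and $\la_n:=\|B_n\|_2^2\to\I$. Then for some $l$ and along a subsequence,
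\[
 \tilde A_n(x):=\la_n^{-1}A_n(X_l+x/\la_n)
\]
converges weakly in $\dot H^1$ to some $A_\I$ that has a zero mode. Moreover, \eqref{conc} holds with $A_n$ in place of $A(t_n)$.
\end{prop}
\begin{proof}
Put $\mu_n:=\|\na\tot\psi_n\|_2$ and
\[
 \tau_n:=N\|\si\cdot(p+A_n)\psi_n\|_2^2,\qquad
 \kappa_n:=N\sum_lZ_l\int\frac{|\psi_n|_\h^2}{|x-X_l|}\,dx.
\]
Dropping the repulsion from the energy, and using Hardy's inequality and \eqref{Q3}, we have
\EQ{
 \tau_n+\frac{\la_n}{8\pi\al^2}\le E+\kappa_n,\qquad \kappa_n\lec\mu_n,\qquad \mu_n^2\lec\tau_n+\la_n^2.}
For large $n$ these imply $\mu_n\sim\kappa_n\sim\la_n$ and $\tau_n\lec\la_n$. After passing to a subsequence, one index $l$ contributes a fixed fraction of $\kappa_n$.

Let $\Psi_n(x):=\la_n^{-3/2}\psi_n(X_l+x/\la_n)$, where only the first particle is rescaled. Define
\[
 q_n(\phi):=\|\phi\|_2^2+\|\na\phi\|_2^2+\la_n\|\si\cdot(p+\tilde A_n)\phi\|_2^2.
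\]
Then $\|\na\tilde A_n\|_2=1$, $q_n(\Psi_n)\lec1$ and $\int|x|^{-1}|\Psi_n|_\h^2\,dx\gtrsim1$. Expand $\Psi_n$ in an orthonormal basis for the positions and spins of the other particles. Both quadratic forms are sums over the coefficients. Hence some nonzero coefficient $\phi_n\in H^1(\R^3;\C^2)$ satisfies
\EQ{
 \int|x|^{-1}|\phi_n|^2\,dx\ge c\,q_n(\phi_n),}
with $c>0$ independent of $n$. Normalize $q_n(\phi_n)=1$.

Along a subsequence, $\phi_n\rightharpoonup\phi$ in $H^1$ and $\tilde A_n\rightharpoonup A_\I$ in $\dot H^1$. The form $\int|x|^{-1}|\phi|^2$ is weakly continuous on $H^1(\R^3)$, so $\phi\ne0$. By Rellich's theorem, $\tilde A_n\phi_n\to A_\I\phi$ in $L^1_{\rm loc}$. Since $\|\si\cdot(p+\tilde A_n)\phi_n\|_2^2\le1/\la_n$, the limit $\phi$ is a zero mode of $A_\I$.

Finally, $\tilde A_n\to A_\I$ in $L^3_{\rm loc}$, and the $L^3$ norm is invariant under our rescaling. So the lower limit in \eqref{conc} is at least $\|A_\I\|_3\in(0,\I]$, and \eqref{FL} finishes the proof.
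\end{proof}

\section{A priori bound in the operator domain}\label{sect:apriori}
For a solution of \eqref{MPn}, put
\EQ{\label{def Y}
 Y(t):=e+\|\psi(t)\|_{H^2}+\|\p A(t)\|_{H^1}.}

\begin{prop}\label{prop:apriori}
For every $M\ge1$ there is $C$, independent of $n\in[1,\I]$, with the following property. If $U$ solves \eqref{MPn} on an interval containing $0$, and $|\cE|\le M$ and $\|B(t)\|_2\le M$ on that interval, then
\EQ{\label{dexp}
 \log Y(t)\le Ce^{C|t|}\log Y(0).}
\end{prop}
\begin{proof}
Implicit constants depend on $M$. By Lemma \ref{lem:energy}, $\|\psi\|_{H^1}+\|\p A\|_2\lec1$. We treat $t\ge0$; the other direction is the same.

Let $I=[t_0,t_0+T]$, and suppose that
\EQ{\label{boot}
 \sup_IY\le\bar Y,\qquad TL\le\eta,\quad\text{where }L:=\log(\bar Y^2),}
for a small $\eta$ to be chosen. Put $S:=\|\psi\|_{L^2(I;L^\I)}$. By \eqref{J0},
\[
 \|\Box A\|_{L^1L^2}\lec T+T^{1/2}S.
\]
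Theorem \ref{thm:Stz}, with $\La=\bar Y^2$ and $g=0$, gives
\[
 S\lec L^{1/2}(1+T^{1/2}S)\le L^{1/2}+\eta^{1/2}S.
\]
For small $\eta$ the last term is absorbed. Hence
\EQ{\label{S small}
 T^{1/2}S\lec\eta^{1/2},\qquad \|\Box A\|_{L^1L^2}\lec\eta^{1/2}.}

Next we estimate the wave. By \eqref{J1} and \eqref{S small}, $\|\Box A\|_{L^1H^1}\lec\eta^{1/2}\bar Y$. The energy inequality yields
\EQ{\label{A2}
 \|\p A\|_{L^\I H^1}\lec Y(t_0)+\eta^{1/2}\bar Y.}
Lemma \ref{lem:free}, Duhamel's formula and interpolation between $L^2$ and $\dot H^1$ also give
\EQ{\label{A4}
 \|\dot A\|_{L^4L^4}\lec\|\p A(t_0)\|_{\dot H^{1/2}}+\|\Box A\|_{L^1\dot H^{1/2}}\lec\bar Y^{1/2}.}

For the wave function, we insert \eqref{A4} and \eqref{S small} into \eqref{dotQ}. By H\"older's inequality in time,
\EQ{
 \|\dot Q\psi\|_{L^1L^2}\lec T^{1/2}\bar Y^{1/2}S^{1/2}\bar Y^{1/2}+(T+T^{1/2}S)\bar Y\lec\eta^{1/4}\bar Y.}
By \eqref{dotpsi}, this bounds the increase of $\|\dot\psi\|_2=\|H(A)\psi\|_2$. Together with \eqref{ell} and \eqref{A2}, we conclude that
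\EQ{\label{step}
 \sup_IY\le C_1Y(t_0)+C_1\eta^{1/4}\bar Y,}
for some $C_1=C_1(M)\ge2$.

Fix $\eta$ so that also $C_1\eta^{1/4}\le1/4$. If $Y(t_0)\le e^y$, take $\bar Y=4C_1e^y$. Then \eqref{step} improves the bound in \eqref{boot} to $\bar Y/2$. Since $Y$ is continuous and $y\ge1$, it follows that
\EQ{
 Y(t)\le2C_1e^y\qquad\text{for }0\le t-t_0\le c/y,}
with $c=c(M)>0$. Put $y_k:=\log Y(0)+k\log(2C_1)$. By induction, $\log Y\le y_k$ up to the time
\[
 \sum_{i<k}\frac c{y_i}\ge\frac c{\log(2C_1)}\log\frac{y_k}{y_0}.
\]
This proves \eqref{dexp}.
\end{proof}

\section{Difference estimate}\label{sect:diff}
Differences have to be measured below the level of $\X^2$. We work in the energy space, and use Theorem \ref{thm:Stz} a second time.

\begin{prop}\label{prop:diff}
For any $R,T_0\ge1$ there are $C,\theta>0$ with the following property. Let $U_1$ and $U_2$ solve \eqref{MPn} with truncation parameters $n_1,n_2\ge n$, on an interval containing $0$ of length at most $T_0$. Suppose that $\|U_k(t)\|_{\X^2}\le R$ there. Then
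\EQ{
 \sup_t\|U_1(t)-U_2(t)\|_{\X^1}\le C\big(\|U_1(0)-U_2(0)\|_{\X^1}+1/n\big)^\theta.}
\end{prop}
\begin{proof}
Implicit constants depend on $R$. Put
\[
 w:=\psi_1-\psi_2,\qquad a:=A_1-A_2,\qquad d(t):=\|U_1(t)-U_2(t)\|_{\X^1},
\]
and $G:=Q(A_1)-Q(A_2)$. Then
\EQ{\label{eq w}
 i\dot w=H(A_1)w+g,\qquad g:=G\psi_2,\qquad \|g\|_2\lec\|a\|_{H^1}.}
Since $\|(1-\Pi_n)J\|_2\le n^{-1}\|\na J\|_2$, \eqref{Jdiff} gives $\|\Box a\|_2\lec d+1/n$.

Let $\La\ge e+R^2$. Let $I=[t_0,t_0+T]$ with $T\log\La\le\eta$, where $\eta$ is small. Put $d_0:=d(t_0)$, $\bar d:=\sup_Id$ and $\varepsilon:=\La^{-1/2}+1/n$. The energy inequalities for $a$ and $w$ give, on $I$,
\EQ{\label{low}
 \|a\|_{H^1}+\|\dot a\|_2+\|w\|_2\lec d_0+\eta\bar d+\varepsilon.}
We apply Lemma \ref{lem:wave} to $a$, and Theorem \ref{thm:Stz} to \eqref{eq w}, noting that $\|\Box A_1\|_2\lec1$. This yields
\EQ{\label{sup diff}
 T^{1/2}\big(\|a\|_{L^2L^\I}+\|w\|_{L^2L^\I}\big)\lec\eta^{1/2}\bar d+\varepsilon.}

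It remains to control $\na w$. The source $g$ contains $(\si\cdot\curl a)\psi_2$, whose derivative is not controlled by $d$. So we include it in the energy:
\EQ{\label{def F}
 \cF:=\LR{w,H(A_1)w}+2\re\LR{w,G\psi_2}.}
Differentiate by \eqref{Leib}. The terms containing $\dot w$ add up to $2\re\LR{\dot w,i\dot w}=0$, so that
\EQ{\label{dF}
 \dot\cF=\LR{w,\dot Q_1w}+2\re\LR{w,\dot G\psi_2}+2\re\LR{Gw,\dot\psi_2},}
where $\dot Q_1:=\p_tQ(A_1)$.

The first term of \eqref{dF} is bounded by
\[
 \|\dot A_1\|_3\|w\|_6\|\na w\|_2+\big(\|\dot A_1\|_3\|A_1\|_6+\|\na\dot A_1\|_2\big)\|w\|_4^2\lec d^2.
\]
In the second term, we move the curl from $\dot a$ onto $\LR{w,\si\psi_2}_\h$. That term is then bounded by
\[
 \|\dot a\|_2\big(\|w\|_6\|\na\psi_2\|_3+\|\na w\|_2\|\psi_2\|_\I\big)
 +\|\p_t(a\cdot(A_1+A_2))\|_2\|w\|_2\|\psi_2\|_\I\lec d^2.
\]
In the third term we have only $\|\dot\psi_2\|_2\lec1$. There we use
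\[
 \|Gw\|_2\lec\|a\|_\I\|\na w\|_2+\|a\|_6\|w\|_3+\|\na a\|_2\|w\|_\I
 \lec d\,\big(d+\|a\|_\I+\|w\|_\I\big).
\]
Integrating \eqref{dF} and using \eqref{sup diff}, we find on $I$
\EQ{
 \cF\lec d_0^2+\eta^{1/2}\bar d^{\,2}+\varepsilon\bar d.}
On the other hand, \eqref{ell} and \eqref{eq w} give $\|\na\tot w\|_2^2\le2\cF+C(\|w\|_2^2+\|a\|_{H^1}^2)$. Combining these with \eqref{low}, and fixing $\eta$ small, we obtain
\EQ{\label{diff step}
 \bar d+\varepsilon\le C_2(d_0+\varepsilon),}
where $C_2\ge2$ and $\eta$ depend only on $R$.

Let $\tau:=\eta/(4\log C_2)$. The interval $[0,\tau]$ is covered by at most $1+\tau\eta^{-1}\log\La$ intervals of the above kind. Hence, with $\delta:=d(0)+1/n$,
\EQ{
 \sup_{[0,\tau]}d\le C_2\La^{1/4}(\delta+\La^{-1/2}).}
If $\delta=0$, let $\La\to\I$. If $\delta>0$ is small, take $\La=\delta^{-2}$. For the remaining values of $\delta$, use $d\lec1$. In all cases $\sup_{[0,\tau]}d\lec\delta^{1/2}$. Repeating this at most $1+T_0/\tau$ times in each time direction proves the proposition.
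\end{proof}

\section{Global wellposedness below the critical charge}\label{sect:GWP}
We now prove Theorem \ref{main}. Uniqueness is the case $n=\I$ of Proposition \ref{prop:diff}, and the conservation laws were shown in Section \ref{sect:pre}.

\subsection{Local existence}
Let $\|U_0\|_{\X^2}\le R$. For $n<\I$, let $U_n$ be the solution of \eqref{MPn} given by Lemma \ref{lem:trunc}, with the field components of the data truncated by $\Pi_n$. Choose $M=M(R)$ so that $|\cE(U_n)|\le M$ and $\|\p A_n(0)\|_2\le M/2$ for all $n$.

As long as $|t|\le1$ and $\|B_n\|_2\le M$, Proposition \ref{prop:apriori} bounds $Y$ in terms of $R$. It then bounds $\|\Box A_n\|_2$ and $\|A_n\|_2$ as well. So $\|\p A_n(t)\|_2\le M/2+C(R)|t|$. By continuity and Lemma \ref{lem:trunc}, all the $U_n$ exist on some interval $[-T(R),T(R)]$, where they are bounded in $\X^2$ in terms of $R$.

Their initial data are within $O(1/n)$ of $U_0$ in $\X^1$. By Proposition \ref{prop:diff}, they converge in $C\X^1$ to some $U\in L^\I\X^2$. By \eqref{Jdiff} and the continuity of $Q$, the limit satisfies \eqref{MP}. Since $J\in L^\I H^1$, the wave equation gives $A\in CH^2\cap C^1H^1$. The function $\psi$ is bounded in $H^2$ and Lipschitz in $L^2$, so $\|\psi(t)-\cU(t,0)\psi(0)\|_2$ is constant, and hence zero. Therefore $U\in C\X^2$.

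\subsection{Continuous dependence}
Let $U_k(0)\to U(0)$ in $\X^2$. Consider first an interval $[0,T]$ on which these solutions exist and are uniformly bounded in $\X^2$. Proposition \ref{prop:diff} gives $U_k\to U$ in $C\X^1$. By \eqref{Udiff} and unitarity, the propagators $\cU_k(t,s)$ converge to $\cU(t,s)$ uniformly in $t,s$ and on compact subsets of $L^2$.

Put $z_k(t):=\|U_k(t)-U(t)\|_{\X^2}$. The maps $U\mapsto J\in H^1$ and $U\mapsto\dot Q\psi\in L^2$ are continuous polynomials on $\X^2$, so their increments are $O(z_k)$. The set $\{\dot Q\psi(t)\}_{0\le t\le T}$ is compact in $L^2$, and $\dot\psi_k(0)\to\dot\psi(0)$ in $L^2$. Hence \eqref{dotpsi} and the energy inequality for the wave give
\EQ{
 \|(\dot\psi_k-\dot\psi)(t)\|_2+\|\p(A_k-A)(t)\|_{H^1}\le o(1)+C\int_0^tz_k\,ds,}
uniformly in $t$. By \eqref{ell},
\[
 \|\psi_k-\psi\|_{H^2}\lec\|\dot\psi_k-\dot\psi\|_2+\|U_k-U\|_{\X^1}.
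\]
Gronwall's inequality now gives $\sup z_k\to0$. A compact subinterval of $(T_-,T_+)$ is covered by finitely many steps of the local theory, with $R$ larger than the $\X^2$ norm of $U$ on it. This proves the continuity statement.

\subsection{The dichotomy}
Suppose that $\|B(t)\|_2$ is bounded on $[0,T_+)$. Then Lemma \ref{lem:energy}(1) bounds $(\psi,\p A)$ in $H^1\times L^2$, so $\|A(t)\|_2$ grows at most linearly. Proposition \ref{prop:apriori} gives $\|U(t)\|_{\X^2}\le\exp(Ce^{Ct})$. The local existence time depends only on this norm, so $T_+=\I$. This is case (1).

Otherwise $\|B(t_n)\|_2\to\I$ for some $t_n\to T_+$. By conservation of the energy and Lemma \ref{lem:energy}, condition \eqref{S} fails and $\ga=1$. Proposition \ref{prop:zero}, applied to $U(t_n)$, gives the rest of case (2). Negative times are treated in the same way. This completes the proof of Theorem \ref{main}. \qed

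\begin{proof}[Proof of Corollary \ref{cor}]
The inequalities in (a) and (b) are strict, so they persist for some $\al'>\al$. The results of \cite{FLL} and \cite{LLS}, applied with $\al'$, give \eqref{S} with $\beta=1/(8\pi\al'^2)$. Case (c) is Lemma \ref{lem:energy}(3).
\end{proof}

\appendix
\section{Table of notation}
{\small
\begin{center}
\begin{tabular}{l|l|l}
\hline
symbols & meaning & location\\
\hline
$H(A)$, $V$, $Q(A)$ & Hamiltonian and its parts & \eqref{def H}, \eqref{def Q}\\
$\h$, $\|\psi\|_q$ & Fibre space and mixed norms & \eqref{def norm}\\
$J$, $\cE$, $\p A$ & Current, energy, field derivatives & \eqref{def J}, \eqref{def E}\\
$U$, $\X^s$ & Unknowns and phase spaces & after \eqref{def E}\\
$\cU(t,s)$ & Linear propagator & before \eqref{dotpsi}\\
$\Pi_n$, $P_\la$ & Sharp and smooth frequency cut-offs & \eqref{MPn}, Section \ref{sect:Stz}\\
$Y$, $\cF$ & Higher norm, energy of a difference & \eqref{def Y}, \eqref{def F}\\
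\hline
\end{tabular}
\end{center}}

\end{document}
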